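\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\ssp}{\mathcal{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Osc}{\operatorname{Osc}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{assumption}{Assumption}

\begin{document}

\title[Processor Sharing Networks with General Distributions]{Stability and Diffusion Approximation of Multiclass Processor Sharing Networks with General Distributions}
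\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stability and a heavy traffic limit theorem for open multiclass networks of processor sharing stations with renewal arrivals, arbitrary Markov routing, and generally distributed service times. A subcritical network is positive Harris recurrent, under the usual conditions on the interarrival times, whenever its service times have finite means and none is deterministic. In heavy traffic, with finite second moments and nonlattice service laws, the measure-valued state of an initially empty network converges to a linear image of an explicit semimartingale reflecting Brownian motion. Both results follow from a classification of the fluid model solutions that are bounded in the past. This classification rests on an entropy identity for the Jacobian of the map that carries a job along its route.
\end{abstract}

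\maketitle

\section{Introduction}

Networks of processor sharing (PS) stations are a standard model of time-shared computer and communication systems. With Poisson arrivals they have a product-form stationary law for all service time distributions \cite{BCMP,Bar,Kel}. With other arrivals the product form is lost, and two basic questions arise. Is the network stable when every station has load less than one? Is it approximated by a reflecting Brownian motion when the loads approach one? The Poisson case does not decide these questions. Last-in-first-out networks have the same product form, and Bramson \cite{Bra21} showed that renewal arrivals can make them unstable.

For PS networks with exponential service times, both questions were answered by Bramson \cite{Bra96,Bra98} and Williams \cite{Wil98b}. In that case the queue lengths have the same law as under a head-of-the-line discipline, and phase-type laws can be reached by adding classes. For general service laws this reduction is unavailable, and the state must record the residual service time of every job. To our knowledge, the resulting measure-valued theory \cite{GPW,Gro,BJ,GBE,Loe} has been confined to one station, and both questions have remained open for networks. We answer them here.

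We consider $J$ stations and $K$ classes. Jobs arrive according to renewal processes and change class according to a Markov chain. If $Z_j(t)$ is the number of jobs at station $j$, then a job that stays there throughout $[s,t]$ receives an amount of service equal to the \emph{service potential}
\begin{equation}\label{eq:G}
G_j(s,t)=\int_s^t\frac{du}{Z_j(u)}.
\end{equation}
A job may return to a station any number of times, and classes at one station may have different service laws.

\medskip
\noindent\textbf{Contributions.}
\begin{enumerate}[label=(C\arabic*)]
\item \emph{Fluid model:} We formulate a fluid model on the whole time axis, in which stations may empty and refill. We show that a solution bounded in the past vanishes in the subcritical case and is constant in the critical case (Theorem \ref{thm:fluid}).
\item \emph{Stability:} We prove that subcritical PS networks with non-deterministic service times are stable. Only first moments are assumed (Theorem \ref{thm:stab}).
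\item \emph{Diffusion model:} We prove state space collapse and convergence to a semimartingale reflecting Brownian motion (SRBM), with any number of bottlenecks. Only second moments are assumed, and the service laws need not have densities (Theorem \ref{thm:ht}).
\end{enumerate}

\medskip
\noindent\textbf{Methodology.}
We use a transport representation like the one that Loeser \cite{Loe} used for an overloaded PS station with reneging. There the state is written as the marked arrival stream, transported by the service potential. The noise in the stream is split into an averaged term and a martingale term, and it is estimated before the random potential is substituted. What remains is a closed equation for the potential.

Here the transport runs along whole routes. The mark of a job is its entire itinerary, so all the noise enters with the exogenous arrivals, and the transport is a composition of one map per visit. In \cite{Loe} the closed equation is linearized and handled by Gr\"onwall's inequality. That step needs a bounded fluid time horizon and a queue bounded away from zero, and we have neither. Instead we differentiate the transport with respect to the arrival time. A visit to station $j$ multiplies the Jacobian by the ratio of the queue lengths at its end and at its start. The logarithms of these ratios telescope when summed over all jobs, which yields an entropy identity. A downcrossing estimate makes the identity valid even when stations empty.

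\medskip
\noindent\textbf{Relation to prior work.}
The closest network results are those of Bramson and Williams mentioned above. For one station, Gromoll, Puha and Williams \cite{GPW} obtained the fluid limit, and Gromoll \cite{Gro} obtained the diffusion limit under $4+\epsilon$ moments of the service law. Lambert, Simatos and Zwart \cite{LSZ} treated the queue length under two moments for Poisson arrivals. One station with several classes and feedback was studied by Ben Tahar and Jean-Marie \cite{BJ} and by Ghazali, Ben Tahar and Ezzidani \cite{GBE}. Proportionally fair networks, a related model, were analyzed with phase-type laws in \cite{Mas,VZZ}.

The use of entropy as a Lyapunov function for these networks is due to Bramson \cite{Bra96}. Lyapunov functionals for measure-valued fluid models without routing appear in \cite{PTFA,PW}. We pass from fluid limits to stability as in Dai \cite{Dai}. We pass to the diffusion limit through shifted fluid-scale windows and an oscillation inequality, as in \cite{Bra98,Wil98a,Wil98b}. The closed subgroup argument in \S\ref{sec:class} is in the spirit of the Choquet--Deny theorem.

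Our results have three restrictions. If some service time is deterministic, we prove only that queues grow sublinearly. The diffusion limit excludes lattice laws; see Remark \ref{rem:degenerate}. It is also proved only for networks that start empty, whereas \cite{Gro,Wil98b} allow nonzero initial states.

\medskip
\noindent\textbf{Organization.}
Notation and the model complete this section, and \S\ref{sec:main} contains the theorems. The fluid and stability theorems are proved in \S\ref{sec:fluid}, and the diffusion theorem in \S\ref{sec:diff}.

\subsection{Notation}
Let $[n]=\{1,\dots,n\}$. For a vector $x$, put $|x|=\sum_i|x_i|$. The positive and negative parts of a real number $x$ are $x^+$ and $x^-$, and $1/0=\infty$. Lebesgue measure is $\Leb$, and $\ran\Phi$ is the range of a map $\Phi$. The space $\M$ of finite measures on $\R_+$ has the weak topology. Path spaces have the Skorokhod $J_1$ topology. A sequence of processes is C-tight if it is tight and all its limit points are continuous. A term $o_P(1)$ tends to zero in probability.

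\subsection{Model Setup}

\paragraph{(i) Arrivals:}
Each class $k$ in a nonempty set $\mathcal A\subset[K]$ has an exogenous arrival process $E_k$. It is a possibly delayed renewal process whose interarrival times are strictly positive with finite mean $1/\alpha_k$. Put $\alpha_k=0$ for $k\notin\mathcal A$.

\paragraph{(ii) Service and routing:}
Class $k$ is served at station $\sigma(k)$, where $\sigma:[K]\to[J]$ is onto. Its service times have law $\nu_k$ on $(0,\infty)$, with finite mean $\bar v_k$. After service, a class $k$ job joins class $k'$ with probability $P_{kk'}$ and leaves with the remaining probability. The matrix $P$ has spectral radius less than one. All interarrival times, service times and routing decisions are independent. We assume that every entry of $\lambda=(I-P^{\top})^{-1}\alpha$ is positive. The load of station $j$ is $\rho_j=\sum_{k:\sigma(k)=j}\lambda_k\bar v_k$.

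\paragraph{(iii) Service discipline:}
Each station works at unit rate and divides its effort equally among the jobs present. Thus a visit to station $j$ that starts at time $s$ and requires service $v$ ends at the time $t$ with $G_j(s,t)=v$.

\paragraph{(iv) Itineraries:}
We sample all the classes and service times of a job when it arrives. Its \emph{itinerary} is $\omega=(k_1,v_1;\dots;k_L,v_L)$, and we write
\[
j_l=\sigma(k_l),\qquad V_j(\omega)=\sum_{l:j_l=j}v_l,\qquad |\omega|=\sum_{l\le L}v_l .
\]
The space $\Omega$ of itineraries is a disjoint union of copies of $(0,\infty)^L$, one for each class sequence. Let $Q_k$ be the law of an itinerary that starts in class $k$, and put $\Lambda=\sum_k\alpha_kQ_k$. Since $L$ has geometric tails,
\[
\Lambda(\Omega)=|\alpha|,\qquad \int V_j\,d\Lambda=\rho_j,\qquad \int L(1+|\omega|)\,d\Lambda<\infty .
\]
A class sequence is \emph{possible} if it has positive $\Lambda$-measure. On such a sequence, $\Lambda$ is a multiple of $\nu_{k_1}\otimes\dots\otimes\nu_{k_L}$. Every station occurs on some possible sequence.

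\paragraph{(v) State descriptor:}
The measure $\ssp_k(t)\in\M$ has a unit atom at the residual service time of each class $k$ job. The Markov state $\X(t)$ consists of these residual service times and the residual interarrival times. It does not record future visits. The norm $\|x\|$ of a state is the number of jobs plus the sum of all residual service and interarrival times. The \emph{workload} $W_j(t)$ is the service that the jobs present at time $t$ still require from station $j$, future visits included.

\section{Main Results}\label{sec:main}

A law is \emph{nonlattice} if it is not concentrated on any set of the form $c+c'\mathbb Z$. In particular, every law that is not purely atomic is nonlattice.

The fluid and stability results concern a single network. The diffusion result concerns a sequence of networks, indexed by a superscript $r\in\N$, in which $J,K,\sigma,P$ and $\mathcal A$ are fixed. For that result we assume the following.

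\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Each network starts empty, and its arrival processes are undelayed.
\item The interarrival and service laws have finite second moments. They converge weakly, together with their second moments, to laws on $(0,\infty)$ with finite second moments. Symbols without the superscript $r$ refer to these limits.
\item Each limit law $\nu_k$ is nonlattice.
\item For some $d\in[J]$, we have $r(1-\rho_j^r)\to\theta_j\in\R$ for $j\le d$, and $\rho_j<1$ for $j>d$.
\end{enumerate}
\end{assumption}

\subsection{Fluid Model Results}
Let $z:\R\to\R_+^J$ be continuous. For $j\in[J]$ and $h\in\R$, we define a partial map $\Phi_{j,h}$ of $\R$ and a weight $w_{j,h}$. If $z_j(u)=0$, put $\Phi_{j,h}(u)=u$ and $w_{j,h}(u)=1$. If $z_j(u)>0$, look for a point $u'$ in the same component of $\{z_j>0\}$ with $\int_u^{u'}dt/z_j(t)=h$. If there is none, $\Phi_{j,h}(u)$ is undefined. Otherwise put
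\[
\Phi_{j,h}(u)=u',\qquad w_{j,h}(u)=\frac{z_j(u')}{z_j(u)} .
\]
For $h>0$, this is the exit time of fluid that enters station $j$ at time $u$ and requires service $h$. Fluid passes through an empty station instantly.

\begin{defi}[Fluid Model Solution]
A \emph{fluid model solution} is a continuous function $z:\R\to\R_+^J$, bounded on $(-\infty,0]$, with two properties.
\begin{enumerate}
\item For $\Leb\otimes\Lambda$-almost every $(a,\omega)$, the times $T_0=a$ and $T_l=\Phi_{j_l,v_l}(T_{l-1})$, $l\le L$, are all defined.
\item For all $j\in[J]$ and $t\in\R$,
\begin{equation}\label{eq:fluid}
z_j(t)=\int_\Omega\int_\R\sum_{l:j_l=j}1_{\{T_{l-1}(a,\omega)\le t<T_l(a,\omega)\}}\,da\,\Lambda(d\omega).
\end{equation}
\end{enumerate}
\end{defi}

\begin{thm}[Classification of fluid model solutions]\label{thm:fluid}
Let $z$ be a fluid model solution.
\begin{enumerate}[label=(\alph*)]
\item If $\rho_j<1$ for all $j$ and no $\nu_k$ is a point mass, then $z\equiv0$.
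\item If $\rho_j\le1$ for all $j$ and every $\nu_k$ is nonlattice with finite second moment, then $z$ is constant, and $z_j=0$ whenever $\rho_j<1$.
\end{enumerate}
\end{thm}

Recall that a law is \emph{spread out} if some convolution power of it has a nonzero absolutely continuous part.

\begin{thm}[Stability]\label{thm:stab}
Suppose that $\rho_j<1$ for all $j$.
\begin{enumerate}[label=(\roman*)]
\item From every initial state, $Z(t)/t\to0$ almost surely.
\item If no $\nu_k$ is a point mass, then there is $T<\infty$ such that
\[
\limsup_{\|x\|\to\infty}\frac{\E_x\|\X(T\|x\|)\|}{\|x\|}\le\frac12 .
\]
\item If no $\nu_k$ is a point mass, and the interarrival laws are spread out with unbounded support, then $\X$ is positive Harris recurrent.
\end{enumerate}
\end{thm}

\subsection{Diffusion Model Results}
Put $\hat Z^r(t)=r^{-1}Z^r(r^2t)$, and define $\hat\ssp_k^r$ and $\hat W^r$ in the same way. Let $V=(V_1,\dots,V_d)^\top$, and let $c_k^2$ be the squared coefficient of variation of the limiting interarrival law of class $k$. Define $d\times d$ matrices $\Gamma$ and $\Sigma$ by
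\begin{align}
\Gamma_{ij}&=\int\sum_{l:j_l=j}\Big(\tfrac12v_l^2\,1_{\{i=j\}}+v_l\sum_{l'>l:\,j_{l'}=i}v_{l'}\Big)\,d\Lambda,\label{eq:Gamma}\\
\Sigma&=\sum_{k\in\mathcal A}\alpha_k\Big(\operatorname{Cov}_{Q_k}(V)+c_k^2\,\E_{Q_k}[V]\,\E_{Q_k}[V]^\top\Big).\notag
\end{align}

\begin{defi}[Diffusion Model Solution]\label{def:srbm}
A \emph{diffusion model solution} is a continuous adapted $\R_+^d$-valued process $Z^*$, on some filtered probability space, such that
\[
\Gamma Z^*(t)=X(t)+Y(t),\qquad t\ge0 .
\]
Here $X$ is a Brownian motion with respect to the filtration, started at $0$, with drift $-\theta$ and covariance matrix $\Sigma$. The process $Y$ is continuous, adapted and nondecreasing, $Y(0)=0$, and $Y_j$ increases only when $Z_j^*=0$.
\end{defi}

\begin{thm}[Diffusion approximation]\label{thm:ht}
Under Assumption \ref{ass}, the matrix $\Gamma$ is invertible, and a diffusion model solution $Z^*$ exists and is unique in law. With $R=\Gamma^{-1}$, it is the SRBM in $\R_+^d$ started at $0$ with drift $-R\theta$, covariance matrix $R\Sigma R^\top$ and reflection matrix $R$. Put $Z_j^*=0$ for $j>d$. Then, in $D([0,\infty),\R^J\times\M^K)$,
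\[
\big(\hat Z^r,(\hat\ssp_k^r)_{k\in[K]}\big)\Rightarrow\big(Z^*,(Z^*_{\sigma(k)}\,\pi_k)_{k\in[K]}\big),
\qquad\text{where }\pi_k(dx)=\lambda_k\,\nu_k((x,\infty))\,dx .
\]
\end{thm}

\begin{rem}\label{rem:degenerate}
For $J=K=1$ the limit is the one found in \cite{Gro}. For networks, some nondegeneracy of the service laws is needed. Suppose that jobs arrive at rate one and visit stations $1,2,1$ with deterministic service times $\frac12,1,\frac12$. Then both loads equal one and every entry of $\Gamma$ equals $\frac12$, so $\Gamma$ is singular.
\end{rem}

\section{Proofs of Fluid Limit Results}\label{sec:fluid}

\subsection{Compactness}
We first describe sample paths and fluid model solutions in a common language. A \emph{job} is a point $(\omega,t_0,\dots,t_L)$ with $\omega\in\Omega$ and real times $t_0\le\dots\le t_L$. It is \emph{present} at $t$ if $t_0\le t<t_L$. Its $l$th visit is \emph{in progress} at $t$ if $t_{l-1}\le t<t_l$. For a measure $\Pi$ on the Polish space of jobs, the \emph{input} $N$ is the image of $\Pi$ under $(t_0,\omega)$. The \emph{queue length} $z_j(t)$ is the mass of the jobs that have a visit to $j$ in progress at $t$.

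We call $\Pi$ a \emph{schedule} if $N$ is finite on bounded time intervals, $z$ is locally bounded, and every visit of almost every job satisfies
\begin{equation}\label{eq:sched}
t_{l-1}<t_l\ \text{ and }\ \int_{t_{l-1}}^{t_l}\frac{du}{z_{j_l}(u)}=v_l,
\qquad\text{or}\qquad t_{l-1}=t_l\ \text{ and }\ z_{j_l}(t_l)=0 .
\end{equation}
A fluid model solution has a schedule, namely the image of $\Leb\otimes\Lambda$ under $(\omega,T_0,\dots,T_L)$.

A sample path of the network has a schedule too. Give each job unit mass, and let the initial jobs arrive at time $0$ with their residual service times as $v_1$. At negative times, add fictitious jobs with input $\Leb\otimes\Lambda$ and $t_0=\dots=t_L$. These jobs are never present, so $z=0$ on $(-\infty,0)$.

For $t\in\R$ and $c>0$, let $\Pi^{(t,c)}$ be obtained by replacing each $t_l$ with $(t_l-t)/c$ and dividing the mass by $c$. This is again a schedule, with queue length $z(t+c\,\cdot)/c$. The operation leaves the input $\Leb\otimes\Lambda$ unchanged.

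We use two elementary facts. First, by \eqref{eq:sched}, almost every job of a schedule satisfies
\begin{equation}\label{eq:age}
t-t_0\le b|\omega|\qquad\text{if }t\in[t_0,t_L]\text{ and }|z|\le b\text{ on }[t_0,t].
\end{equation}
Second, for any measure $\Pi$ on jobs and any $j$, $q$ and $\epsilon>0$,
\begin{equation}\label{eq:low}
\Pi\Big(\text{for some $l$: }j_l=j,\ t_{l-1}\le q<t_l,\ \inf_{[t_{l-1},t_l)}z_j<\epsilon\Big)\le2\epsilon .
\end{equation}
Indeed, if $z_j(u)<\epsilon$, then the visits to $j$ in progress at both $u$ and $q$ have mass less than $\epsilon$. These sets are nested as $u$ varies on one side of $q$, so each side contributes at most $\epsilon$.

\begin{lem}\label{lem:compact}
Let $\Pi^n$ be schedules with inputs $N^n$ and queue lengths $z^n$, and let $b<\infty$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item $N^n\to\Leb\otimes\Lambda$ weakly on $I\times\Omega$ for every bounded interval $I$;
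\item $\limsup_n\sup_{[-M,0]}|z^n|\le b$ for every $M$;
\item $\lim_{M\to\infty}\limsup_n\Pi^n(t_0<-M,\ t_L>t)=0$ for every $t\le0$.
\end{enumerate}
Then, along a subsequence, $z^n$ converges locally uniformly to a fluid model solution, and $\Pi^n$ converges to its schedule weakly on $\{t_0\in I\}$ for every bounded interval $I$.
\end{lem}

\begin{proof}
\emph{Step 1: a limit measure.} By (i) and (ii), on any bounded interval we have $|z^n(u)|\le b+1+|\alpha|u^+$ for large $n$. The reciprocal of this bound is not integrable at $+\infty$. Hence, given $I$ and $A$, there is a time by which, for all large $n$, the jobs with $t_0\in I$ and $|\omega|\le A$ have left. Together with (i), this shows that the restrictions of $\Pi^n$ to $\{t_0\in I\}$ are tight. A diagonal argument gives a limit $\Pi$ with input $\Leb\otimes\Lambda$. Let $z$ be its queue length. By weak convergence and (iii),
\begin{equation}\label{eq:cc}
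z^n(s_n)\to z(t)\qquad\text{if }s_n\to t\text{ and }\Pi(t_l=t\text{ for some }l)=0 .
\end{equation}
This covers all but countably many $t$, and for these $t$ we get $|z(t)|\le b+|\alpha|t^+$.

\emph{Step 2: visits of positive length.} Fix $j$, $l$, a rational $q$, and $\epsilon>0$. By \eqref{eq:sched} and \eqref{eq:low}, outside a set of $\Pi^n$-mass $2\epsilon$, the jobs with $j_l=j$ and $t_{l-1}<q<t_l$ satisfy
\[
\int_{t_{l-1}}^{t_l}\frac{du}{z_j^n(u)\vee\epsilon}=v_l .
\]
The primitives of $1/(z_j^n\vee\epsilon)$ converge locally uniformly to that of $1/(z_j\vee\epsilon)$. By the portmanteau theorem, the same statement holds for $\Pi$ and $z$. Take $\epsilon=2^{-i}$ and apply the Borel--Cantelli lemma and monotone convergence. It follows that $\int_{t_{l-1}}^{t_l}du/z_{j_l}(u)=v_l$ for $\Pi$-almost every job with $t_{l-1}<t_l$.

\emph{Step 3: continuity.} Disintegrate $\Pi$ with respect to $\omega$. Given $\omega$, the distribution of $t_0$ has no atoms. Suppose that the same is true of $t_{l-1}$. By Step 2, $t_l=t$ forces $t_{l-1}$ to be either $t$ or a point $u<t$ with $\int_u^t ds/z_{j_l}(s)=v_l$. There is at most one such $u$, by the bound on $z$. So the distribution of $t_l$ has no atoms either. Therefore \eqref{eq:cc} holds for every $t$. This implies that $z$ is continuous and that $z^n\to z$ locally uniformly.

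\emph{Step 4: the transport maps.} Apply \eqref{eq:low} to $\Pi$, for all rational $q$. It shows that almost every visit of positive length has $z_{j_l}>0$ on $[t_{l-1},t_l]$. By Step 2, such a visit has $t_l=\Phi_{j_l,v_l}(t_{l-1})$. Next, \eqref{eq:sched} gives $t_l-t_{l-1}\ge v_l\inf_{[t_{l-1},t_l]}z^n_{j_l}$ under $\Pi^n$, and this inequality passes to the limit. Hence almost every visit of length zero has $z_{j_l}(t_l)=0$, and again $t_l=\Phi_{j_l,v_l}(t_{l-1})$. Thus $z$ is a fluid model solution with schedule $\Pi$.
\end{proof}

\subsection{An Entropy Identity}\label{sec:entropy}
In this subsection and the next, $z$ is a fluid model solution, $\Pi$ is its schedule, and $b>0$ bounds $|z|$ on $(-\infty,0]$. Constants $C$ may depend on $b$ and the network. Time translates of $z$ are also fluid model solutions, so it is enough to argue at times $t\le0$.

Let $\Upsilon$ be the measure on visits given by $\int F\,d\Upsilon=\int\sum_{l\le L}F(a,\omega,l)\,d\Pi$. By \eqref{eq:age}, for $s\le0$ the visits that start or end in $[s-1,s]$ have $\Upsilon$-mass at most $\int L(1+b|\omega|)\,d\Lambda$. Hence the total variation measure of $z_j$ satisfies
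\begin{equation}\label{eq:BV}
|dz_j|([s-1,s])\le C,\qquad s\le0 .
\end{equation}

Each $\Phi_{j,h}$ is strictly increasing on its domain. It is the identity on $\{z_j=0\}$. The rest of its domain is open, and there it is continuously differentiable with derivative $w_{j,h}$. So $w_{j,h}$ is its Jacobian: $\Leb(\Phi_{j,h}(B))=\int_Bw_{j,h}$ for Borel subsets $B$ of the domain. Put
\[
\xi_l=\log w_{j_l,v_l}(T_{l-1}),\qquad \ell_l=\xi_1+\dots+\xi_l,\qquad\ell_0=0 .
\]
By composition, for $\Lambda$-almost every $\omega$ and every Borel $f\ge0$,
\begin{equation}\label{eq:jac}
\int_\R f(T_l(a,\omega))\,e^{\ell_l(a,\omega)}\,da=\int_{\ran T_l(\cdot,\omega)}f(u)\,du .
\end{equation}

The next lemma controls the logarithms near the zeros of $z$. For a visit of positive length, put
\[
\eta=\log\frac{\max_{[T_{l-1},T_l]}z_{j_l}}{z_{j_l}(T_l)},
\]
and put $\eta=0$ for other visits. Note that $\xi_l^-\le\eta$.

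\begin{lem}\label{lem:down}
For $s\le0$ and $x\ge0$, we have $\Upsilon(s-1<T_l\le s,\ \eta>x)\le Ce^{-x}$.
\end{lem}

\begin{proof}
We may assume that $x\ge\log4$. Fix $j$ and a number $y\le b$ of the form $2^i$, $i\in\mathbb Z$. Consider the visits in question that are at station $j$ and on which the maximum of $z_j$ lies in $[y,2y)$. They satisfy $z_j(T_l)<y'$, where $y'=2ye^{-x}\le y/2$.

Let $\tau_0$ be the first time from $s-1$ on at which $z_j\le y'$. Given $\tau_p$, wait until $z_j\ge y$, and let $\tau_{p+1}$ be the next time at which $z_j\le y'$. Each visit under consideration contains a time $u$ with $z_j(u)\ge y$. The first time from $u\vee(s-1)$ on at which $z_j\le y'$ is one of the $\tau_p$, and by continuity it is smaller than $T_l$. So the visit is in progress at some $\tau_p\le s$.

At each such time the mass at station $j$ is at most $y'$. The visits therefore have mass at most $2e^{-x}y(1+n_y)$, where $n_y$ is the number of downcrossings of $[y/2,y]$ by $z_j$ during $[s-1,s]$. These intervals have disjoint interiors, so $\sum_yyn_y\le2|dz_j|([s-1,s])$. Also $\sum_yy\le2b$. Sum over $y$ and $j$ and use \eqref{eq:BV}.
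\end{proof}

For each job, we interpolate the $\ell_l$ in time. Put $\ell(t)=0$ for $t<T_0$ and $\ell(t)=\ell_L$ for $t\ge T_L$, and
\[
\ell(t)=\ell_{l-1}+\log\frac{z_{j_l}(t)}{z_{j_l}(T_{l-1})}\qquad\text{for }T_{l-1}\le t<T_l .
\]
The \emph{entropy} of the solution is
\[
H(t)=-\int_{\{T_0\le t<T_L\}}\ell(t)\,d\Pi .
\]
Let $\varphi(x)=e^x-1-x$, which is positive for $x\ne0$.

\begin{prop}\label{prop:entropy}
The function $H$ is finite, and it is bounded on $(-\infty,0]$. For all $s<t$,
\begin{gather}
H(t)\ge\int_{\{T_0\le t<T_L\}}\varphi(\ell(t))\,d\Pi+\sum_j(1-\rho_j)z_j(t),\label{eq:Hlow}\\
H(s)-H(t)=\int_{\{s<T_L\le t\}}\varphi(\ell_L)\,d\Pi+\int\Leb\big((s,t]\setminus\ran T_L(\cdot,\omega)\big)\,\Lambda(d\omega).\label{eq:Hid}
\end{gather}
In particular, $H$ is nonincreasing.
\end{prop}

\begin{proof}
\emph{Upper bound.} Let $t\le0$. The integral of $\ell(t)^-$ over the jobs present at $t$ is at most $H_1(t)+H_2(t)$, where
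\[
H_1(t)=\int\xi_l^-\,1_{\{T_l\le t<T_L\}}\,d\Upsilon,\qquad
H_2(t)=\int\log^+\frac{z_{j_l}(T_{l-1})}{z_{j_l}(t)}\,1_{\{T_{l-1}\le t<T_l\}}\,d\Upsilon .
\]
With the convention that a term with $z_j(t)=0$ vanishes,
\begin{equation}\label{eq:H2}
H_2(t)\le\sum_jz_j(t)\log\frac b{z_j(t)}\le Jb .
\end{equation}

Write $H_1=\sum_{i\ge0}H_{1,i}$, where $H_{1,i}(t)$ is the contribution of the visits with $t-i-1<T_l\le t-i$. Such a visit contributes only if $\sum_{l'>l}v_{l'}>i/b$. Given the first $l$ stages of $\omega$, this event has probability at most $\psi(i/b)$, where $\psi(x)=\max_kQ_k(|\omega|>x)$. Moreover, $T_l$ and $\xi_l$ depend only on $a$ and those $l$ stages. Therefore
\begin{equation}\label{eq:H1}
H_{1,i}(t)\le\psi(i/b)\,U(t-i),\qquad U(s):=\int\xi_l^-\,1_{\{s-1<T_l\le s\}}\,d\Upsilon\le C,
\end{equation}
where the last bound is from Lemma \ref{lem:down}. The means are finite, so $\sum_i\psi(i/b)<\infty$ and $H_1$ is bounded.

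\emph{Lower bound.} Fix $\omega$ and $l$, put $j=j_l$, and suppose that $z_j(t)>0$. By \eqref{eq:jac} for $T_{l-1}$,
\[
\int1_{\{T_{l-1}\le t<T_l\}}e^{\ell(t)}\,da\le z_j(t)\int1_{\{u\le t<\Phi_{j,v_l}(u)\}}\frac{du}{z_j(u)}\le z_j(t)\,v_l .
\]
If $z_j(t)=0$, the left side vanishes. Summing over $l$ and integrating over $\omega$ gives
\[
\int_{\{T_0\le t<T_L\}}e^{\ell(t)}\,d\Pi\le\sum_j\rho_jz_j(t).
\]
So $\ell(t)$ is integrable over the jobs present at $t$. These jobs have mass $|z(t)|$, and $-x=\varphi(x)+1-e^x$. This proves \eqref{eq:Hlow}.

\emph{The identity.} Let $s<t\le0$. For $\epsilon\ge0$, let $\Delta^\epsilon$ be the increment of $\log(z_{j_l}+\epsilon)$ over $[T_{l-1},T_l]\cap[s,t]$, taken to be zero unless this interval has positive length. Each $z_j$ is continuous and locally of bounded variation. For $\epsilon>0$, Fubini's theorem and \eqref{eq:fluid} give
\[
\int\Delta^\epsilon\,d\Upsilon=\sum_j\int_s^t\frac{z_j\,dz_j}{z_j+\epsilon}=\sum_j\Big[z_j-\epsilon\log(z_j+\epsilon)\Big]_s^t .
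\]
As $\epsilon\downarrow0$, the positive and negative parts of $\Delta^\epsilon$ increase to those of $\Delta^0$. The negative part of $\Delta^0$ is at most $\eta$ on visits that end in $(s,t]$, and at most $\log(b/z_{j_l}(t))$ on visits in progress at $t$. It is integrable by Lemma \ref{lem:down} and \eqref{eq:H2}. By monotone convergence, $\Delta^0$ is integrable and $\int\Delta^0\,d\Upsilon=|z(t)|-|z(s)|$.

The sum of $\Delta^0$ over the visits of one job is $\ell(t)-\ell(s)$. Hence
\[
|z(t)|-|z(s)|=\int_{\{s<T_L\le t\}}\ell_L\,d\Pi-H(t)+H(s).
\]
Conservation of mass says that the left side equals $|\alpha|(t-s)-\Pi(s<T_L\le t)$. Consequently
\[
H(s)-H(t)=\int_{\{s<T_L\le t\}}\varphi(\ell_L)\,d\Pi+\Big(|\alpha|(t-s)-\int_{\{s<T_L\le t\}}e^{\ell_L}\,d\Pi\Big).
\]
By \eqref{eq:jac}, this is \eqref{eq:Hid}.
\end{proof}

\subsection{Classification of Fluid Model Solutions}\label{sec:class}
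When all loads are at most one, $H$ is nonnegative and nonincreasing. To prove that $H\equiv0$, it is then enough to show that $\liminf_{t\to-\infty}H(t)=0$.

\begin{proof}[Proof of Theorem \ref{thm:fluid}(a)]
\emph{Step 1: a limit at $-\infty$.} The schedules $\Pi^{(-n,1)}$ satisfy the hypotheses of Lemma \ref{lem:compact}, with (iii) following from \eqref{eq:age}. Let $\tilde z$ be a subsequential limit, with schedule $\tilde\Pi$. In Steps 1 and 2, the maps $\tilde T_l$ and $\Phi_{j,h}$ are those of $\tilde z$.

Fix $s<t$. Since $H$ has a finite limit at $-\infty$, both terms on the right of \eqref{eq:Hid}, taken over $(s-n,t-n]$, tend to zero. For each $\delta>0$ there is $C_\delta$ with $|e^x-1|\le\delta+C_\delta\varphi(x)$. So the integral of $|e^{\ell_L}-1|$ over the jobs that leave in $(s-n,t-n]$ also tends to zero. By \eqref{eq:jac}, the image of $\Pi^{(-n,1)}$ under $(t_L,\omega)$ converges to $\Leb\otimes\Lambda$ in total variation on $(s,t]\times\Omega$.

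By weak convergence and condition (iii) of Lemma \ref{lem:compact}, the image of $\tilde\Pi$ under $(t_L,\omega)$ is therefore $\Leb\otimes\Lambda$. Thus, for almost every $\omega$, the increasing map $\tilde T_L(\cdot,\omega)$ preserves Lebesgue measure. It is then a translation on its domain.

\emph{Step 2: the limit vanishes.} Fix a possible class sequence. We show by induction on $l$ that $\tilde z_{j_l}\equiv0$. Assume this for all smaller indices, so that $\tilde T_{l-1}$ is the identity, and put $j=j_l$.

The law $\nu_{k_l}$ is not a point mass. By Fubini's theorem, there are two itineraries to which Step 1 applies and which differ only in their $l$th service times $v<v'$. Let $\Psi$ be the composition of their common maps after stage $l$. There are constants $D\le D'$ such that $\Psi(\Phi_{j,v}(u))=u+D$ and $\Psi(\Phi_{j,v'}(u))=u+D'$ for almost every $u$. Put $c=D'-D$. Since $\Psi$ is injective,
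\[
\Phi_{j,v'}(u)=\Phi_{j,v}(u+c)\qquad\text{for almost every }u .
\]
If $c=0$, then $\tilde z_j=0$ almost everywhere, and hence everywhere.

Suppose that $c>0$. For almost every $u$ we have $\Phi_{j,v'}(u)\ge u+c$, so $\tilde z_j>0$ on $[u,u+c]$ and $\int_u^{u+c}ds/\tilde z_j(s)=v'-v$. Hence $\tilde z_j$ is positive and $c$-periodic. By \eqref{eq:fluid}, the total service given at station $j$ during $[0,t]$ is $\int_0^t\tilde z_j(u)\,du/\tilde z_j(u)=t$. It goes to jobs that arrive in $(0,t]$ or are present at time $0$. By dominated convergence,
\[
t\le\rho_jt+\int_{\{t_0\le0<t_L\}}\Big(V_j\wedge\frac t{\min\tilde z_j}\Big)d\tilde\Pi=\rho_jt+o(t).
\]
This contradicts $\rho_j<1$ and completes the induction. Thus $\tilde z\equiv0$.

\emph{Step 3: the entropy vanishes.} We now have times $s_n\to-\infty$ with $z(s_n)\to0$. By \eqref{eq:H2}, $H_2(s_n)\to0$. By \eqref{eq:age}, for every $A$, the visits of the jobs present at $s_n$ have total $\Upsilon$-mass at most
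\[
A|z(s_n)|+b\int_{\{L>A\}}L|\omega|\,d\Lambda .
\]
So this mass tends to zero. The uniform integrability in Lemma \ref{lem:down} then gives $H_{1,i}(s_n)\to0$ for each $i$. By \eqref{eq:H1} and dominated convergence, $H_1(s_n)\to0$. Hence $H\equiv0$, and \eqref{eq:Hlow} gives $z\equiv0$.
\end{proof}

In the critical case, convergence of $z$ at $-\infty$ would not be enough. A nearly empty station could oscillate rapidly, and the jobs that pass through it would carry nonzero values of $\xi_l$ to the other stations. We therefore work with the Jacobians directly.

\begin{proof}[Proof of Theorem \ref{thm:fluid}(b)]
\emph{Step 1: flat maps.} Call a Borel set $B$ \emph{thin} if $\Leb(B\cap[-t,0])=o(t)$ as $t\to\infty$. Let $\Phi$ be a finite composition of maps $\Phi_{j,h}$, and let $w$ be its Jacobian, the product of the corresponding weights. Since $|z|\le b$ on $(-\infty,0]$, the displacement $\Phi(u)-u$ is bounded near $-\infty$. Let $\good_\delta(\Phi)$ be the set of $u$ in the domain of $\Phi$ with $|\log w(u)|\le\delta$. Call $\Phi$ \emph{flat} if $\good_\delta(\Phi)$ has thin complement for every $\delta>0$.

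Preimages of thin sets under a flat map are thin, because $w\ge e^{-1}$ on $\good_1(\Phi)$. It follows that compositions of flat maps are flat. A composition that extends a flat map is flat, since the two Jacobians agree almost everywhere on the smaller domain. The inverse of a flat map is also flat. Indeed, for every $\delta'\le\delta$, the set $\good_\delta(\Phi^{-1})$ contains $\Phi(\good_{\delta'}(\Phi))$, whose lower density at $-\infty$ is at least $e^{-\delta'}$.

Now $\Phi_{j,-h}$ is the inverse of $\Phi_{j,h}$, and $\Phi_{j,h+h'}$ extends $\Phi_{j,h}\circ\Phi_{j,h'}$. Therefore
\[
\mathcal S_j=\{h\in\R:\Phi_{j,h}\text{ is flat}\}
\]
is a subgroup of $\R$.

\emph{Step 2: $\mathcal S_j$ is closed.} Let $|h|\le1$ and $s\le-b$. For $u$ with $z_j(u)>0$, let $I_u$ be the set of $t$ in the same component of $\{z_j>0\}$ with $|\int_u^tdt'/z_j(t')|\le|h|$. Then $t\in I_u$ if and only if $u\in I_t$, and $\int_{I_t}du/z_j(u)\le2|h|$. For $u\le s$ we have $I_u\subset[u-b,u+b]$.

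Suppose that $u\le s$ and $u\notin\good_\delta(\Phi_{j,h})$. Then $z_j(u)>0$ and
\[
|dz_j|(I_u)\ge(1-e^{-\delta})z_j(u).
\]
This is clear if $\Phi_{j,h}(u)$ is defined. If it is not, then $I_u$ extends to an endpoint of the component, where $z_j$ vanishes. By Fubini's theorem and \eqref{eq:BV},
\begin{align*}
(1-e^{-\delta})\Leb\big([s-1,s]\setminus\good_\delta(\Phi_{j,h})\big)
&\le\int_{s-1}^s1_{\{z_j(u)>0\}}\frac{|dz_j|(I_u)}{z_j(u)}\,du\\
&\le2|h|\,|dz_j|([s-1-b,s+b])\le C|h| .
\end{align*}

Now let $h$ be in the closure of $\mathcal S_j$, and take $h'\in\mathcal S_j$ with $|h-h'|\le1$. We have
\[
\good_{2\delta}(\Phi_{j,h})\supset\good_\delta(\Phi_{j,h'})\cap\Phi_{j,h'}^{-1}\big(\good_\delta(\Phi_{j,h-h'})\big).
\]
The complement of the right side has upper density at most $Ce^\delta(1-e^{-\delta})^{-1}|h-h'|$ at $-\infty$. Letting $h'\to h$ shows that $h\in\mathcal S_j$.

\emph{Step 3: $\mathcal S_j=\R$.} By Proposition \ref{prop:entropy}, $\int_{\{T_L\le0\}}\varphi(\ell_L)\,d\Pi<\infty$. Hence $T_L(\cdot,\omega)$ is flat for almost every $\omega$.

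Fix a possible class sequence and suppose that $\mathcal S_{j_1}=\dots=\mathcal S_{j_{l-1}}=\R$. Then $T_{l-1}$ is flat. Put $j=j_l$. By Fubini's theorem, we can fix all service times except the $l$th so that $T_L=\Psi\circ\Phi_{j,v}\circ T_{l-1}$ is flat for all $v$ in a set $B$ with $\nu_{k_l}(B)=1$. Here $\Psi$ is the composition of the maps after stage $l$.

By Step 1, $\Psi\circ\Phi_{j,v}$ is flat for $v\in B$. For $v,v'\in B$, the map $\Phi_{j,v'-v}$ extends $(\Psi\circ\Phi_{j,v})^{-1}\circ(\Psi\circ\Phi_{j,v'})$. So $B-B\subset\mathcal S_j$. Every proper closed subgroup of $\R$ has the form $c\mathbb Z$, and $\nu_{k_l}$ is nonlattice. Hence $\mathcal S_j=\R$. By induction, all the maps $\Phi_{j,h}$ are flat.

\emph{Step 4: the entropy vanishes.} For fixed $\omega$, $l$, $h$ and $\delta$, Steps 1 and 3 show that $|\log w_{j_l,h}(T_{l-1}(a,\omega))|\le\delta$ outside a thin set of $a$. By \eqref{eq:age} and dominated convergence,
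\[
\Upsilon(-t<T_l\le0,\ |\xi_l|>\delta)=o(t).
\]
Together with Lemma \ref{lem:down}, this gives $\int_{-t}^0U(s)\,ds=o(t)$. By \eqref{eq:H1}, $\int_{-t}^0H_1(s)\,ds=o(t)$.

For $H_2$, parametrize a visit by $s=\Phi_{j_l,h}(T_{l-1})$ with $0\le h<v_l$, and write $w=w_{j_l,h}(T_{l-1})$. Then $ds=z_{j_l}(T_{l-1})\,w\,dh$ and $w\log^+(1/w)\le1\wedge|\log w|$. So
\[
\int_{-t}^0H_2(s)\,ds\le b\int\sum_{l\le L}\int_0^{v_l}\int_{-t-b|\omega|}^0\big(1\wedge|\log w|\big)\,da\,dh\,\Lambda(d\omega)=o(t),
\]
by dominated convergence and $\int|\omega|^2\,d\Lambda<\infty$. Hence $H\equiv0$.

\emph{Step 5: $z$ is constant.} By \eqref{eq:Hlow}, almost every job has $\ell(q)=0$ at every rational time $q$ at which it is present. So $z_{j_l}$ is constant during almost every visit. If $z_j(t)>0$, then a positive mass of visits to $j$ have $T_{l-1}<t<T_l$. Thus $z_j$ is locally constant on $\{z_j>0\}$, and by continuity it is constant. Then $T_l-T_{l-1}=v_lz_{j_l}$, and \eqref{eq:fluid} reads $z_j=\rho_jz_j$.
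\end{proof}

\subsection{A Finite Window Version}
We restate Theorem \ref{thm:fluid} in a form that applies to sample paths. Fix continuous functions $f_1\equiv1,f_2,\dots$ on $\Omega$, bounded by one in absolute value, that determine weak convergence of finite measures. Let $\chi:\N\to\R_+$ tend to zero, and let $M\in\N$. A schedule is \emph{$(b,\chi,M)$-regular} if
\begin{enumerate}[label=(R\arabic*)]
\item $|z|\le b$ on $[-M,0]$;
\item $\big|\int_{(s,t]\times\Omega}f_i\,dN-(t-s)\int f_i\,d\Lambda\big|\le1/M$ for $i\le M$ and $-M\le s<t\le M$;
\item $\Pi(t_0<t-m,\ t_L>t)\le\chi(m)+1/M$ for $m\in[M]$ and $t\in[-M,0]$.
\end{enumerate}
For a function $g(\omega,l,x)$ of an itinerary, a stage $l\le L$ and a residual service time $x\ge0$, put
\begin{align*}
\Pi[g]&=\int\sum_{l\le L}1_{\{t_{l-1}\le0<t_l\}}\,g\Big(\omega,l,\int_0^{t_l}\frac{du}{z_{j_l}(u)}\Big)\,d\Pi,\\
\gamma_j(g)&=\int\sum_{l:j_l=j}\int_0^{v_l}g(\omega,l,x)\,dx\,\Lambda(d\omega).
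\end{align*}

\begin{prop}\label{prop:window}
Assume the hypotheses of part (a) or part (b) of Theorem \ref{thm:fluid}. Given $b$, $\chi$, $\delta>0$ and a bounded continuous $g$, there is $M$ such that every $(b,\chi,M)$-regular schedule satisfies
\[
\sum_{j:\rho_j<1}z_j(0)\le\delta\qquad\text{and}\qquad\Big|\Pi[g]-\sum_j\gamma_j(g)z_j(0)\Big|\le\delta .
\]
\end{prop}

\begin{proof}
Otherwise there are $(b,\chi,n)$-regular schedules $\Pi^n$, $n\in\N$, that violate the conclusion. They satisfy the hypotheses of Lemma \ref{lem:compact}. By Theorem \ref{thm:fluid}, along a subsequence $z^n$ converges locally uniformly to a constant $z$, with $z_j=0$ when $\rho_j<1$.

If $z_j=0$, then the contribution of station $j$ to $\Pi^n[g]$ is at most $z_j^n(0)\sup|g|$ in absolute value, which tends to zero. If $z_j>0$, then $\int_0^tdu/z_j^n(u)\to t/z_j$ locally uniformly. By weak convergence and (R3), the contribution of station $j$ converges to
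\[
\int\sum_{l:j_l=j}\int_\R1_{\{0<T_l\le v_lz_j\}}\,g(\omega,l,T_l/z_j)\,da\,\Lambda(d\omega).
\]
Since $T_l(\cdot,\omega)$ is a translation, this equals $\gamma_j(g)z_j$. So the conclusion holds for large $n$ in the subsequence, a contradiction.
\end{proof}

\subsection{Proof of Stability}

\begin{proof}[Proof of Theorem \ref{thm:stab}(i)]
Let $\Pi$ be the schedule of the sample path. By the strong law of large numbers, the schedules $\Pi^{(0,n)}$ almost surely satisfy the hypotheses of Lemma \ref{lem:compact}. Any limit $z$ vanishes on $(-\infty,0]$, so $H(0)=0$. Proposition \ref{prop:entropy} then gives $z\equiv0$. Hence $Z(n\,\cdot)/n\to0$ locally uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}(ii)]
Take initial states $x_n$ with $r_n=\|x_n\|\to\infty$. Build all the networks from the same i.i.d.\ sequences: for each class, one of interarrival times, one of itineraries of new jobs, and one of continuations for initial jobs. Let $\Pi^n$ be the schedule of the $n$th network, with time and mass divided by $r_n$.

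Every arrival stream starts by scaled time $1$. By the strong law, there is a constant $C_0$, depending only on the network, such that almost surely
\begin{equation}\label{eq:adm}
\begin{gathered}
\int_{[0,1]\times\Omega}(1+|\omega|)\,dN^n\le C_0\quad\text{for large }n,\\
\sup_{1\le s<t\le T}\Big|\int_{(s,t]\times\Omega}f\,dN^n-(t-s)\int f\,d\Lambda\Big|\to0
\end{gathered}
\end{equation}
for every $T$ and every $f$ among the $f_i$ and the $V_j$. Steps 1--3 hold on this event, for every fixed $T$.

\emph{Step 1: old jobs.} Put $\chi(m)=C_0/m+\int(|\omega|-m)^+\,d\Lambda$. For fixed $c\ge1$ and $m$, we claim that
\begin{equation}\label{eq:old}
\Pi^n(t_0<t-cm,\ t_L>t)\le c\,\chi(m)+o(1),
\end{equation}
uniformly over those $t\le T$ for which $|z^n|\le c$ on $(-\infty,t]$.

By \eqref{eq:age}, the jobs counted have $|\omega|\ge(t-t_0)/c>m$. Those with $t_0\in[0,1]$ have mass at most $C_0/m$. The others have $t_0>1$ and $t-c|\omega|\le t_0\le t-cm$, and this set has $\Leb\otimes\Lambda$-measure at most $c\int(|\omega|-m)^+\,d\Lambda$. The claim follows from \eqref{eq:adm} and the portmanteau theorem, applied along convergent sequences of times $t$.

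\emph{Step 2: a bound independent of $T$.} Let $M$ be given by Proposition \ref{prop:window} for $b=1$, this $\chi$, $\delta=1/4$ and $g=0$. Fix $c\ge2$ with $(C_0+|\alpha|)/c<1/M$. We claim that $|z^n|<c/2$ on $[0,T]$ for large $n$.

If not, for infinitely many $n$ there is a first time $\tau_n\le T$ at which $|z^n|\ge c/2$. We have $|z^n(0)|\le1$, and later upward jumps of $|z^n|$ are at most $K/r_n$. So $|z^n|\le c$ up to time $\tau_n$ for large $n$. By \eqref{eq:adm}, \eqref{eq:old} and the choice of $c$, the schedule $(\Pi^n)^{(\tau_n,c)}$ is $(1,\chi,M)$-regular for large $n$. Hence $|z^n(\tau_n)|\le c/4$, a contradiction.

\emph{Step 3: the queues become small.} Put $\bar m=\max_k\int|\omega|\,dQ_k$, and define $\delta$ by $(1+J(\bar m+1))\delta=1/2$. Let $M'$ be given by Proposition \ref{prop:window} for $b=1$, $\chi$, $\delta/c$ and $g=0$, and put $t_*=1+cM'$. For large $n$, all the schedules $(\Pi^n)^{(t,c)}$ with $t\in[t_*,T]$ are $(1,\chi,M')$-regular. So $|z^n|\le\delta$ on $[t_*,T]$.

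\emph{Step 4: the workloads become small.} Now fix $T$ with $(1-\rho_j)(T-t_*)>C_0+t_*$ for all $j$. This choice depends only on the network. Let $\bar W_j^n$ be the scaled workload, and let $\bar F_j^n$ be the part of it due to visits that have not started.

Given the Markov state at a fixed time, the continuations of the jobs present are independent. Their laws depend only on the classes of the jobs, and their mean sizes are at most $\bar m$. By Step 3 and the weak law of large numbers, $\bar F_j^n(t)\le\bar m\delta+o_P(1)$ for each fixed $t\in[t_*,T]$. The process $\bar F_j^n$ increases only at exogenous arrivals. Using a grid of mesh at most $\delta$ and \eqref{eq:adm}, we get
\[
\sup_{[t_*,T]}\bar F_j^n\le(\bar m+1)\delta+o_P(1).
\]

On a subinterval of $[t_*,T]$ during which station $j$ is busy, $\bar W_j^n$ decreases at rate $1-\rho_j$, up to a uniform error $o(1)$. Also $\bar W_j^n(t_*)\le C_0+t_*$ for large $n$. By the choice of $T$, station $j$ is therefore empty at some time in $[t_*,T]$. Whenever it is empty, $\bar W_j^n=\bar F_j^n$. Starting from the supremum of such times, we obtain $\bar W_j^n(T)\le(\bar m+1)\delta+o_P(1)$. The residual interarrival times at time $Tr_n$ are $o(r_n)$ almost surely. Hence
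\[
\|\X(Tr_n)\|/r_n\le\tfrac12+o_P(1).
\]

It remains to check uniform integrability. The norm $\|\X(Tr_n)\|$ is at most the sum of three terms. The first is $r_n$. The second is the total size of the first $\lceil r_n\rceil$ continuations of each class. The third is the sum, over the arrivals up to time $Tr_n$, of $1+|\omega|$ and the next interarrival time; it only increases if every stream has its first arrival at time $0$. After this change and division by $r_n$, all three terms converge almost surely and in $L^1$, by the strong law, Wald's identity and the elementary renewal theorem. So $\|\X(Tr_n)\|/r_n$ is uniformly integrable, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}(iii)]
This is the standard argument of \cite{Dai}. By (ii), there is $\kappa>0$ such that $\E_x\|\X(T\|x\|)\|\le\frac34\|x\|$ whenever $\|x\|>\kappa$. Sample the process at successive times, each step being $T$ times the current norm. Optional stopping shows that $B=\{\|x\|\le\kappa\}$ is reached from any $x$ in mean time at most $4T\|x\|$. Also $\E_x\|\X(1)\|$ is bounded on $B$. So the first visit to $B$ after time $1$ has bounded mean over initial states in $B$. For a closed petite set $B$, these two properties imply positive Harris recurrence \cite{MT}; see also \cite[Theorem 4.1]{Bra08}.

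To see that $B$ is petite, we find a time at which the laws of $\X$ from all $x\in B$ dominate one nonzero measure. Since the interarrival laws are spread out, for each $k\in\mathcal A$ some sum of $n_k$ interarrival times has a component with density bounded below on an interval of length $\kappa+1$. So the law of the $(n_k+1)$st arrival time of stream $k$ dominates a fixed multiple of Lebesgue measure on a unit interval $I_k$, for all $x\in B$.

Choose $C$ beyond all the $I_k$. Take it so large that, for all $x\in B$, the initial jobs and the first $n_k+1$ jobs of each stream have total size at most $C$ with probability at least $1/2$. The next interarrival time of every stream exceeds $2C$ with positive probability. These events and the arrival times above are independent. If the events occur and the arrival times lie in the $I_k$, then the network is empty at time $2C$. Its state is then determined by those arrival times and the next interarrival times. This gives the required measure.
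\end{proof}

\section{Proofs of Diffusion Limit Results}\label{sec:diff}

Assumption \ref{ass} is in force, and $T<\infty$ is fixed. The limit data satisfy the hypotheses of Theorem \ref{thm:fluid}(b). Let $\Pi^r$ be the schedule of the $r$th network, with fictitious input $\Leb\otimes\Lambda$ at negative times, and write $\Pi^{r,t}=(\Pi^r)^{(r^2t,r)}$. Its queue length at time $0$ is $\hat Z^r(t)$.

\subsection{The Input Noise}
Let $\omega_{k,i}$ be the itinerary of the $i$th exogenous job of class $k$. For continuous $f$ with $|f(\omega)|\le C(1+|\omega|)$, put
\[
\hat N_f^r(t)=\frac1r\Big(\sum_{k\in\mathcal A}\sum_{i\le E_k^r(r^2t)}f(\omega_{k,i})-r^2t\int f\,d\Lambda^r\Big).
\]
As in \cite{Loe}, we split this into averaged terms and martingale terms:
\begin{equation}\label{eq:split}
\hat N_f^r(t)=\sum_{k\in\mathcal A}\bigg[\frac{E_k^r(r^2t)-\alpha_k^rr^2t}r\int f\,dQ_k^r+\frac1r\sum_{i\le E_k^r(r^2t)}\Big(f(\omega_{k,i})-\int f\,dQ_k^r\Big)\bigg].
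\end{equation}

By Assumption \ref{ass}(ii), $Q_k^r\to Q_k$ weakly and the second moments of $|\omega|$ converge. Hence
\[
\zeta(A):=\sup_{r,k}\int_{\{|\omega|>A/2\}}|\omega|^2\,dQ_k^r\to0\qquad\text{as }A\to\infty .
\]
The squared interarrival times are uniformly integrable for the same reason. So Donsker's theorem for triangular arrays, its renewal counterpart, and the random time change theorem apply. They show that each summand in \eqref{eq:split} is C-tight, and that $(\hat N^r_{V_i})_{i\le d}$ converges to a driftless Brownian motion with covariance matrix $\Sigma$.

By C-tightness, the increments of $\hat N^r_f$ over intervals of length at most $2M/r$ tend to zero in probability, uniformly on $[0,T+1]$. Also $\Lambda^r\to\Lambda$ weakly. Thus, for every $M$,
\begin{equation}\label{eq:R2}
\mathbb P\big(\Pi^{r,t}\text{ satisfies (R2) for all }t\in[0,T]\big)\to1 .
\end{equation}

Next we bound the work carried by large jobs. We replace the random service potential by the slowest one that is compatible with $|\hat Z^r|\le b$. For $b,A\ge1$, put
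\[
\Xi_A^r(t)=\frac1r\sum|\omega|\,1_{\{|\omega|>A\}}\,1_{\{0\le r^2t-a\le br|\omega|\}},
\]
where the sum is over the real jobs and $a$ is the arrival time. This quantity depends only on the input.

\begin{lem}\label{lem:large}
There is a constant $C_b$ such that $\sup_{t\le T}\Xi_A^r(t)\le C_b\,\zeta(A)+o_P(1)$ for every $A\ge1$.
\end{lem}

\begin{proof}
It suffices to treat one stream $k$. By \eqref{eq:R2}, with probability tending to one, every subinterval of $[0,r^2T]$ of length $r$ contains at most $(|\alpha|+1)r$ arrivals. On this event there are at most $C_1r^2$ arrivals in all, for a constant $C_1$. Fix $\kappa\in(0,1)$. The probability that one of the first $C_1r^2$ jobs has $|\omega|>\kappa r$ is at most $C_1\kappa^{-2}\zeta(2\kappa r)$, which tends to zero.

Say that a job has \emph{type} $n\ge0$ if $2^n<|\omega|\le2^{n+1}$, and let $p_n$ be the probability of type $n$ under $Q_k^r$. Only the types with $A/2<2^n\le\kappa r$ remain to be considered. The type $n$ jobs counted in $\Xi_A^r(t)$ arrived in an interval of length $2^{n+1}br$. On the event above, they lie among $C_2r2^n$ consecutive jobs, where the integer $C_2$ depends only on $b$ and $|\alpha|$.

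Cover the first $C_1r^2$ indices by at most $C_3r2^{-n}$ consecutive blocks of length $C_2r2^n$. At any time, the type $n$ jobs counted lie in at most two blocks. The number $B$ of type $n$ jobs in a block is binomial with mean $\mu_n=C_2r2^np_n$. Since $\E e^B\le e^{2\mu_n}$,
\[
\mathbb P(B\ge2\mu_n+y)\le e^{-y}\le24y^{-4},\qquad y>0 .
\]
Take $y_n=(r2^{-n})^{1/2}$. The probability that some block of some relevant type has $B\ge2\mu_n+y_n$ is at most
\[
24C_3\sum_{n:2^n\le\kappa r}2^n/r\le48C_3\kappa .
\]
Outside these exceptional events, the contribution of the stream to $\Xi_A^r(t)$ is, for all $t\le T$, at most
\[
\frac1r\sum_{n:A/2<2^n\le\kappa r}2^{n+2}(2\mu_n+y_n)\le8C_2\,\zeta(A)+14\sqrt\kappa .
\]
Since $\kappa$ is arbitrary, the lemma follows.
\end{proof}

\subsection{State Space Collapse}
For $b\ge2$, let $\tau_b^r=T\wedge\inf\{t:|\hat Z^r(t)|\ge b-1\}$. At most $K$ jobs enter the network at once, so $|\hat Z^r|\le b$ on $[0,\tau_b^r]$ when $r\ge K$.

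\begin{prop}\label{prop:ssc}
Fix $b\ge2$. The following processes tend to zero in probability, uniformly on $[0,\tau_b^r]$:
\begin{enumerate}[label=(\roman*)]
\item $\hat Z_j^r(t)$, for $j>d$;
\item $\Pi^{r,t}[g]-\sum_j\gamma_j(g)\hat Z_j^r(t)$, for bounded continuous $g$;
\item $\varepsilon_i^r(t):=\hat W_i^r(t)-\sum_{j\le d}\Gamma_{ij}\hat Z_j^r(t)$, for $i\le d$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t\le\tau_b^r$. By \eqref{eq:age}, a job present at time $r^2t$ has age at most $br|\omega|$. If its age exceeds $mr$, then $|\omega|>m/b$. So for $m\ge b$, such jobs have scaled mass at most $\Xi^r_{m/b}(t)$.

Put $\chi(m)=C_b\,\zeta(m/b)$ for $m\ge b$, and $\chi(m)=b$ for $m<b$. Fix $M$. By Lemma \ref{lem:large} and \eqref{eq:R2}, with probability tending to one, all the schedules $\Pi^{r,t}$ with $t\le\tau_b^r$ are $(b,\chi,M)$-regular. Proposition \ref{prop:window} now gives (i) and (ii).

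For (iii), let
\[
g_i(\omega,l,x)=x\,1_{\{j_l=i\}}+\sum_{l'>l:\,j_{l'}=i}v_{l'} .
\]
Then $\hat W_i^r(t)=\Pi^{r,t}[g_i]$. Each $\gamma_j(g_i)$ is finite, and $\gamma_j(g_i)=\Gamma_{ij}$ for $j\le d$. Since $g_i\le|\omega|$ when $x\le v_l$,
\[
0\le\Pi^{r,t}[g_i]-\Pi^{r,t}[g_i\wedge A]\le\Xi_A^r(t),\qquad t\le\tau_b^r .
\]
Apply (i), and apply (ii) to $g_i\wedge A$. Then let $A\to\infty$, using Lemma \ref{lem:large} and $\gamma_j(g_i\wedge A)\uparrow\gamma_j(g_i)$.
\end{proof}

\subsection{Tightness and Identification of the Limit}
A square matrix $R$ is \emph{completely-$S$} if, for each principal submatrix $R'$, some vector $x\ge0$ has $R'x>0$ in every coordinate. We use two published results about such a matrix.

The first is due to Taylor and Williams \cite{TW}. For any drift and any positive definite covariance matrix, an SRBM in the orthant with reflection matrix $R$ exists and is unique in law from each starting point.

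The second is the oscillation inequality \cite[Theorem 5.1]{Wil98a}. Let $z=x+Ry$ be right-continuous paths with left limits. Suppose that $z\ge0$, that $y$ is nonnegative and nondecreasing, and that $y_j$ increases only when $z_j=0$. Then, for a constant $C_R$ depending only on $R$,
\begin{equation}\label{eq:osc}
\Osc(z,[s,t])+\Osc(y,[s,t])\le C_R\Osc(x,[s,t]),
\end{equation}
where $\Osc(x,I)=\sup_{u,u'\in I}|x(u)-x(u')|$.

\begin{proof}[Proof of Theorem \ref{thm:ht}]
\emph{Step 1: the matrices.} By \eqref{eq:Gamma}, $\Gamma+\Gamma^\top=\int VV^\top d\Lambda$. Let $x\in\R^d$ be nonzero. Given the class sequence, $x^\top V$ has variance $\sum_{l:j_l\le d}x_{j_l}^2\operatorname{Var}(\nu_{k_l})$. This is positive for some possible sequence, because nonlattice laws have positive variance. Hence $x^\top\Gamma x>0$ and $x^\top\Sigma x>0$.

So $\Gamma$ is invertible, and $R=\Gamma^{-1}$ also satisfies $x^\top Rx>0$ for $x\ne0$. The same holds for each principal submatrix $R'$. If no $x\ge0$ had $R'x>0$, then the separating hyperplane theorem would give a nonzero $y\ge0$ with $y^\top R'\le0$. Then $y^\top R'y\le0$, which is impossible. Thus $R$ is completely-$S$. Multiplying the equation in Definition \ref{def:srbm} by $R$ and applying \cite{TW} gives existence and uniqueness in law of $Z^*$.

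\emph{Step 2: tightness.} For $i\le d$, put
\[
\hat X_i^r(t)=\hat N^r_{V_i}(t)-r(1-\rho_i^r)t,\qquad\hat Y_i^r(t)=\frac1r\int_0^{r^2t}1_{\{Z_i^r(u)=0\}}\,du .
\]
Then $\hat X^r$ converges to a Brownian motion with drift $-\theta$ and covariance matrix $\Sigma$. A nonempty station works at unit rate, so $\hat W_i^r=\hat X_i^r+\hat Y_i^r$. Writing $\hat Z^r_{[d]}$ for the first $d$ coordinates of $\hat Z^r$, we obtain
\begin{equation}\label{eq:sk}
\hat Z^r_{[d]}=R(\hat X^r-\varepsilon^r)+R\hat Y^r .
\end{equation}
Here $\hat Y_i^r$ increases only when $\hat Z_i^r=0$, and all the processes start at zero. By \eqref{eq:osc} and Proposition \ref{prop:ssc},
\[
\sup_{t\le\tau_b^r}|\hat Z^r(t)|\le C\sup_{t\le T}|\hat X^r(t)|+o_P(1),
\]
with $C$ independent of $b$. Hence $\lim_{b\to\infty}\limsup_r\mathbb P(\tau_b^r<T)=0$. The conclusions of Proposition \ref{prop:ssc} therefore hold uniformly on $[0,T]$, for every $T$. Applying \eqref{eq:osc} to \eqref{eq:sk} on short intervals shows that $(\hat Z^r_{[d]},\hat X^r,\hat Y^r)$ is C-tight.

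\emph{Step 3: identification.} Let $(Z,X,Y)$ be a subsequential limit. It is continuous, $Z\ge0$, $\Gamma Z=X+Y$, and $Y$ is nondecreasing from zero. The relation $\int(\hat Z_i^r\wedge1)\,d\hat Y_i^r=0$ is preserved under locally uniform convergence. So $Y_i$ increases only when $Z_i=0$.

Fix $s\ge0$, and let $e_k^r$ be the first arrival time of stream $k$ after $r^2s$. Then $e_k^r/r^2\to s$ in probability. The increments of the $k$th summand of \eqref{eq:split} after time $e_k^r/r^2$ are, jointly over $k$, independent of $(\hat Z^r,\hat X^r,\hat Y^r)$ on $[0,s]$. These summands are C-tight. It follows that $X(s+\cdot)-X(s)$ is independent of $(Z,X,Y)$ on $[0,s]$. So $X$ is a Brownian motion for the filtration generated by $(Z,X,Y)$, and $Z$ is a diffusion model solution. Uniqueness and Proposition \ref{prop:ssc}(i) give $\hat Z^r\Rightarrow Z^*$.

\emph{Step 4: the measure-valued processes.} For bounded continuous $f$ on $\R_+$, take $g(\omega,l,x)=1_{\{k_l=k\}}f(x)$. Then
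\[
\Pi^{r,t}[g]=\int f\,d\hat\ssp_k^r(t),\qquad\gamma_j(g)=1_{\{j=\sigma(k)\}}\int f\,d\pi_k .
\]
Let $f$ run through a countable convergence determining family, and metrize $\M$ using this family. By Proposition \ref{prop:ssc}(ii) and Step 2, the distance between $\hat\ssp_k^r(t)$ and $\hat Z^r_{\sigma(k)}(t)\,\pi_k$ tends to zero in probability, uniformly on compact time intervals. Together with Step 3, this proves the theorem.
\end{proof}

\end{document}
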